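\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\mcl}{\mathcal}
\newcommand{\sw}{\mathsf w}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\dtop}{\dim_{\mathrm{top}}}

\title{Counting geodesics in higher-dimensional Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $d\geq3$ and $\gamma\in(0,\sqrt{2d})$, the log-correlated Gaussian field on $\R^d$ gives rise to an analog of the Liouville quantum gravity metric, of Hausdorff dimension $d_\gamma$. We prove that the maximal number of geodesics joining two points almost surely lies between $(d+1)^2$ and $(d_\gamma+1)^2$. It is exactly $(d+1)^2$ whenever $d_\gamma<d+1/2$, which holds for all $\gamma$ below an explicit threshold. When $d_\gamma<d+1$, we also show that the maximal number of geodesics from a typical point to another point is $d+1$, and we determine which geodesic networks occur for a dense set of pairs of points.
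\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Liouville quantum gravity (LQG) is the random geometry obtained by weighting Euclidean lengths by the exponential of a log-correlated Gaussian field. In the plane, the resulting metric was constructed in~\cite{DDDF,GM}. The development of a corresponding theory in higher dimensions was proposed in~\cite[Problem 7.19]{GM}.

Fix $d\geq 3$. Let $h$ be the centered Gaussian generalized function on $\R^d$ with covariance $\log|x-y|^{-1}$, with the additive constant chosen so that its average over the unit sphere vanishes. For $\xi>0$ and a suitable mollification $h^*_\ep$ of $h$, consider the metric
\begin{equation}\label{eq-lfpp}
(z,w)\mapsto\inf_{P:z\to w}\int_0^1e^{\xi h_\ep^*(P(t))}|P'(t)|\,dt .
\end{equation}
Ding, Gwynne and Zhuang~\cite{DGZ} proved that, for $\xi$ in the subcritical phase, these metrics have non-degenerate subsequential scaling limits. Contreras Hip and Zhuang~\cite{CZ} showed that each such limit is a \emph{weak $\gamma$-exponential metric}, in the sense recalled in Section~\ref{sec-axioms}. Here the subcritical phase is parametrized by $\gamma\in(0,\sqrt{2d})$, the limit has Hausdorff dimension $d_\gamma$, and
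\[
\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac d\gamma+\frac\gamma2 .
\]
The value of $d_\gamma$ is unknown, but the bound $Q\geq1/\xi-\sqrt{2d}$ of~\cite[Proposition 1.1]{DGZ} gives
\begin{equation}\label{eq-dgamma}
d_\gamma\leq\tfrac12\big(\sqrt{2d}+\gamma\big)^2 .
\end{equation}

A basic question about a random metric is how many geodesics can join two of its points; for planar LQG this is~\cite[Problem 7.14]{GM}. Much is known in two dimensions. For the Brownian map, Le Gall~\cite{LG} showed that at most three geodesics join the root to any point, Angel, Kolesnik and Miermont~\cite{AKM} found the dense geodesic networks, and Miller and Qian~\cite{MQ} proved that the maximum over all pairs is nine. Gwynne~\cite{Gwy} extended the first two results to planar LQG with any $\gamma\in(0,2)$, and showed that the maximum over all pairs is finite. See~\cite{BK} for further results on planar LQG geodesics and~\cite{Dau} for the directed landscape.

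Each of these works uses planarity to force geodesics to cross. To our knowledge, for $d\geq3$ even the finiteness of the number of geodesics between all pairs of points has not appeared in the literature. In this paper we bound this number from above and below for every $d\geq3$ and every $\gamma$, and we compute its maximum when $\gamma$ is small.

\subsection{Main results}

Throughout, $D_h$ is any weak $\gamma$-exponential metric, so our results apply to every subsequential limit of~\eqref{eq-lfpp}. For $z\neq w$, let $G(z,w)$ be the number of $D_h$-geodesics from $z$ to $w$. We write $\dim^\gamma$ for Hausdorff dimension with respect to $D_h$, or to the product metric for sets of pairs, and $\dtop$ for topological dimension. A negative upper bound on a dimension means that the set is empty.

\begin{thm}\label{thm-pairs}
Let $d\geq3$ and $\gamma\in(0,\sqrt{2d})$. Almost surely, the pairs with $G(z,w)\geq(d+1)^2$ are dense in $\R^d\times\R^d$, and
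\begin{equation}\label{eq-pairs}
\dim^\gamma\{(z,w):G(z,w)\geq j\}\leq2d_\gamma+2-\big\lceil2\sqrt j\,\big\rceil,\qquad\forall j\geq2 .
\end{equation}
In particular $(d+1)^2\leq\max G\leq(d_\gamma+1)^2$. If $d_\gamma<d+1/2$, then a.s.
\[
\max_{z\neq w}G(z,w)=(d+1)^2 .
\]
\end{thm}

By~\eqref{eq-dgamma}, the last assertion applies whenever $\gamma<\sqrt{2d+1}-\sqrt{2d}$. For example, in three dimensions the maximum is $16$ for $\gamma<0.196$. When $d_\gamma\geq d+1/2$ we do not determine the exact value.

Our second result concerns geodesics from a typical point. Let $\mcl R_k$ (resp.\ $\mcl R_{\geq k}$) be the set of $w\neq0$ with $G(0,w)=k$ (resp.\ $G(0,w)\geq k$).

\begin{thm}\label{thm-root}
Let $d\geq3$ and $\gamma\in(0,\sqrt{2d})$. Almost surely, the following holds.
\begin{enumerate}
\item For each $k\geq2$ we have $\dim^\gamma\mcl R_{\geq k}\leq d_\gamma+1-k$.
\item For $2\leq k\leq d+1$ and each non-empty open set $V$, we have $\dtop(\mcl R_{\geq k}\cap V)\geq d+1-k$. In particular, $\mcl R_{\geq d+1}$ is dense.
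\item If $d_\gamma<d+1$, then each of $\mcl R_1,\dots,\mcl R_{d+1}$ is dense, $\mcl R_{\geq d+2}$ is empty, and equality holds in assertion 2.
\end{enumerate}
\end{thm}

Following~\cite{AKM,Gwy}, we say that $(z,w)$ induces a \emph{normal $(n,m)$-network} if all geodesics from $z$ to $w$ pass through a point $u\notin\{z,w\}$ with the following properties. We have $G(u,z)=n$ and $G(u,w)=m$. Moreover, two geodesics from $u$ to the same endpoint agree for a positive time and, once they separate, meet again only at that endpoint. Let $N(n,m)$ be the set of such pairs.

\begin{thm}\label{thm-dense}
If $d_\gamma<d+1$, then a.s.\ each of the sets $N(n,m)$ with $1\leq n,m\leq d+1$ is dense in $\R^d\times\R^d$, and the complement of their union is nowhere dense.
\end{thm}

The proofs have three ingredients.
\begin{itemize}
\item The geodesics between two points can realize at most $2d_\gamma$ linearly independent ties. This rests on the bump function perturbation of~\cite[Section 4]{Gwy}, combined with convex analysis.
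\item Sufficiently close geodesics intersect. Here we adapt the attractive geodesics argument of Dembin, Elboim and Peled~\cite{DEP} and iterate it across scales. As a consequence, the number of geodesics is at most quadratic in the number of ties.
\item The lower bounds then follow from topological dimension theory, with no further probabilistic input.
\end{itemize}

\subsection{Open problems}

\begin{ques}
Is the maximal number of geodesics equal to $(d+1)^2$ for all $\gamma\in(0,\sqrt{2d})$?
\end{ques}

In the plane, a topological obstruction makes the set of points joined to the origin by three geodesics countable, whatever the value of $\gamma$~\cite{Gwy}. We know of no such obstruction for $d\geq3$, so the answer may depend on $\gamma$.

\begin{ques}
Suppose that $\gamma$ is small. Is $\mcl R_{d+1}$ uncountable? Does $G$ take every value in $\{1,\dots,(d+1)^2\}$?
\end{ques}

\section{Preliminaries}

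We set up notation in Section~\ref{sec-notation}, recall the axioms in Section~\ref{sec-axioms}, and state the covering estimates that we need in Section~\ref{sec-cover}.

\subsection{Basic notation}\label{sec-notation}

Open Euclidean balls are denoted by $B_r(x)$, and open balls for a metric $D$ by $\mcl B_r(x;D)$. Paths of finite length are parametrized by length and often identified with their ranges. A geodesic is a non-constant shortest path $P:[0,|P|]\to\R^d$.

A \emph{dyadic number} is an integer power of $2$, and a \emph{dyadic point} is an element of $\bigcup_k2^{-k}\Z^d$. A \emph{dyadic cube} is a set $S=s(x+[0,1]^d)$ with $x\in\Z^d$ and $s\leq1/2$ dyadic. We write $|S|=s$, and $2S$ for the concentric closed cube of side $2s$. The constants $c,C>0$ may change from line to line.

\subsection{Weak exponential metrics}\label{sec-axioms}

If $D$ is a length metric and $f$ is continuous, $e^f\cdot D$ is the length metric obtained by integrating $e^f$ against $D$-length. A weak $\gamma$-exponential metric~\cite[Section 1.2]{CZ} is a measurable map $\mathfrak h\mapsto D_{\mathfrak h}$ from generalized functions to metrics inducing the Euclidean topology. It satisfies the following axioms, the first four of which hold a.s.\ whenever $\mathfrak h$ is $h$ plus a possibly random continuous function.
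\begin{enumerate}[I.]
\item \textbf{Length space.} $D_{\mathfrak h}$ is a length metric.
\item \textbf{Locality.} For each deterministic open set $U$, the internal metric of $D_{\mathfrak h}$ on $U$ (the infimum of lengths of paths in $U$) is determined by $\mathfrak h|_U$.
\item \textbf{Weyl scaling.} $D_{\mathfrak h+f}=e^{\xi f}\cdot D_{\mathfrak h}$, simultaneously for all continuous $f$.
\item \textbf{Translation invariance.} For each fixed $x$, $D_{\mathfrak h(\cdot+x)}=D_{\mathfrak h}(\cdot+x,\cdot+x)$.
\item \textbf{Tightness across scales.} Let $h_r(x)$ be the average of $h$ over $\partial B_r(x)$. The metrics $r^{-\xi Q}e^{-\xi h_r(0)}D_h(r\cdot,r\cdot)$, $r>0$, are tight for the local uniform topology, and their subsequential limits are metrics inducing the Euclidean topology.
\end{enumerate}
The explicit normalization in Axiom V comes from~\cite[Theorem 1.6]{CZ}. We also use~\cite[Theorem 1.7]{CZ}: a.s.\ the identity map from Euclidean space to $(\R^d,D_h)$ and its inverse are locally H\"older continuous.

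\subsection{Covering estimates}\label{sec-cover}

Let $D$ be a length metric inducing the Euclidean topology. Let $\mcl S(\tau;D)$ be the family of maximal dyadic cubes $S$ for which $2S$ has $D$-diameter at most $\tau$. These cubes cover $\R^d$.

\begin{defn}
We call $D$ \emph{regular} if it has the following properties.
\begin{enumerate}[(R1)]
\item Closed $D$-bounded sets are compact.
\item $D$ is locally bi-H\"older equivalent to the Euclidean metric.
\item For each $\eta>0$ there is $\ep>0$ such that, for each compact $K$ and all small $g$, every ball $\mcl B_g(x;D)$ with $x\in K$ meets at most $g^{-\eta}$ cubes of $\mcl S(g^{1+\ep};D)$.
\end{enumerate}
\end{defn}

Regularity is preserved by bi-Lipschitz changes of the metric. By (R1), geodesics exist between all pairs of points, and geodesics with convergent endpoints have uniformly convergent subsequences. The next lemma is proven in the appendix.

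\begin{lem}\label{lem-regular}
Almost surely, $D_h$ is regular and every compact set has upper Minkowski dimension at most $d_\gamma$ with respect to $D_h$.
\end{lem}

\section{Counting geodesics}

In this section we deduce our theorems from two propositions, which are proven in Sections~\ref{sec-rank} and~\ref{sec-meet}. For a geodesic $P$, let $\nu_P$ be the length measure on its range. Let $\rk(z,w)$ be the dimension of the affine span of the measures $\nu_P$, as $P$ ranges over the geodesics from $z$ to $w$.

\begin{prop}\label{prop-rank}
Almost surely, any two distinct dyadic points are joined by a unique geodesic. Moreover, for each $n\geq1$ and each dyadic point $o$,
\[
\dim^\gamma\{(z,w):\rk(z,w)\geq n\}\leq2d_\gamma-n,\qquad \dim^\gamma\{w:\rk(o,w)\geq n\}\leq d_\gamma-n .
\]
\end{prop}

\begin{prop}\label{prop-meet}
Almost surely, for every geodesic $\sigma$ there is $\delta>0$ such that every geodesic whose $\delta$-neighborhood contains $\sigma$ intersects $\sigma$.
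\end{prop}

The rest of this section is deterministic. We fix a realization of $D=D_h$ for which Lemma~\ref{lem-regular} and these two propositions hold.

\subsection{Interiors of geodesics}

\begin{lem}\label{lem-finite}
We have $G(z,w)<\infty$ for all $z\ne w$. If $P,P'$ are geodesics from $z$ to $w$, then $\{t:P(t)\neq P'(t)\}$ has finitely many components.
\end{lem}
\begin{proof}
Take finitely many geodesics from $z$ to $w$, and partition their union according to which of them contain a given point. Since $\nu_P$ is one-dimensional Hausdorff measure restricted to $P$, these measures correspond linearly to distinct $0$--$1$ vectors indexed by the parts of positive length. An $n$-dimensional affine space contains at most $2^n$ such vectors, because its points are determined by some $n$ of their coordinates. Hence $G(z,w)\leq2^{\rk(z,w)}\leq2^{2d_\gamma}$. The second claim follows, since replacing $P$ by $P'$ on any one component gives a geodesic.
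\end{proof}

Assertion (ii) below is known as strong confluence. In the plane it is likewise derived from finiteness and an intersection property~\cite{MQ,BK}.

\begin{lem}\label{lem-interior}
Let $P$ be a geodesic and let $0<a<b<|P|$.
\begin{enumerate}[(i)]
\item $P|_{[a,b]}$ is the only geodesic between its endpoints. If $P(0)$ is dyadic, this is also true of $P|_{[0,b]}$.
\item If geodesics $P_n$ converge to $P$ in the Hausdorff distance, then $P([a,b])\subset P_n$ for large $n$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem-finite}, we can find $0<a'<a''<a$ such that each geodesic from $P(0)$ to $P(|P|)$ through $P(a')$ contains $P([a',a''])$. Choose $b<b''<b'<|P|$ symmetrically. Then every geodesic from $P(a')$ to $P(b')$ contains both $P([a',a''])$ and $P([b'',b'])$.

Take dyadic points converging to $P(a')$ and $P(b')$. The geodesics between them converge along a subsequence, so by Proposition~\ref{prop-meet} one of them meets both segments. This geodesic is the only one between its endpoints, so the same is true of its portion between the two meeting points. This gives the first part of (i). If $P(0)$ is dyadic, start the approximating geodesics at $P(0)$ and use only the second segment.

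For (ii), Proposition~\ref{prop-meet} shows that $P_n$ eventually meets both segments. By (i) it follows $P$ in between.
\end{proof}

\subsection{Upper bounds in terms of the rank}

\begin{lem}\label{lem-count}
For all $z\neq w$ we have $G(z,w)\leq\frac14(\rk(z,w)+2)^2$. If $z$ is dyadic, then $G(z,w)\leq\rk(z,w)+1$.
\end{lem}
\begin{proof}
Say that two geodesics from $z$ to $w$ have the same \emph{germ} at $z$ if they share an initial segment, and similarly at $w$. By Lemma~\ref{lem-interior}(i), a geodesic is determined by its two germs. So the geodesics are the edges of a simple bipartite graph whose vertices are the germs.

By Lemma~\ref{lem-finite}, each germ has a short segment which is contained in all geodesics with that germ and is disjoint from the others. Evaluating $\nu_P$ on these segments maps it linearly to the incidence vector of the corresponding edge.

Suppose that the $i$th component of the graph has $a_i$ germs at $z$ and $b_i$ germs at $w$, and put $t_i=a_i+b_i-1\geq1$. The incidence vectors of the edges of a spanning forest are linearly independent, so $\sum_it_i\leq\rk(z,w)+1$. Since $(t+1)^2+(t'+1)^2\leq(t+t'+1)^2$ for $t,t'\geq1$,
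\[
G(z,w)\leq\sum_ia_ib_i\leq\frac14\sum_i(t_i+1)^2\leq\frac14(\rk(z,w)+2)^2 .
\]
If $z$ is dyadic, a geodesic is determined by its germ at $w$. The measures $\nu_P$ are then linearly independent.
\end{proof}

\subsection{Existence of points with $d+1$ geodesics}

Fix a dyadic point $o$, and define $\mcl R_k$ and $\mcl R_{\geq k}$ with $o$ in place of $0$.

\begin{prop}\label{prop-top}
We have $\dtop\mcl R_k\leq0$ for each $k\geq2$, whereas $\dtop(\mcl R_{\geq2}\cap V)\geq d-1$ for each non-empty open set $V$.
\end{prop}

The argument is modeled on Hurewicz's theorem on finite-to-one maps. We use four classical facts about separable metric spaces~\cite[Chapters II--IV]{HW}, with the convention $\dtop\emptyset=-1$.
\begin{enumerate}[(D1)]
\item A space which is a countable union of closed subsets of dimension at most $0$ has dimension at most $0$.
\item $\dtop(A\cup B)\leq\dtop A+\dtop B+1$.
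\item Adding one point to a non-empty set does not change its dimension.
\item The boundary of a non-empty bounded open subset of $\R^d$ has dimension $d-1$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop-top}]
For $y\neq o$, let
\[
H_y:=\{w:D(o,y)+D(y,w)=D(o,w)\}
\]
be the set of points reached by a geodesic from $o$ through $y$. It is closed, and it is connected because it contains the geodesics from $y$ to its points. Call $w$ a \emph{leaf} if $H_w=\{w\}$. By Lemma~\ref{lem-interior}(i), every point of $\mcl R_{\geq2}$ is a leaf.
\medskip

\noindent\textit{Step 1: leaves.}
A point $y\neq o$ which is not a leaf is interior to a geodesic from $o$. After shortening this geodesic, we may assume that it is the only one between its endpoints. Lemma~\ref{lem-interior}(ii) then shows that $y$ lies on the geodesic from $o$ to some dyadic point. So the non-leaves are covered by countably many geodesics from $o$. By Baire's theorem, the leaves are dense.

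Let $P$ be a geodesic from $o$ to a leaf $w$. As $t\uparrow|P|$, the closed connected sets $H_{P(t)}$ decrease to $\{w\}$. By compactness they eventually miss any given Euclidean sphere centered at $w$, so their diameters tend to zero.
\medskip

\noindent\textit{Step 2: the lower bound.}
By Step 1 we can choose a non-leaf $y\neq o$ such that $H_y$ is a bounded subset of $V$. By Lemma~\ref{lem-interior}(ii), each point of $(H_y\cap\mcl R_1)\setminus\{y\}$ is interior to $H_y$. Such points exist by Lemma~\ref{lem-interior}(i). Hence the interior of $H_y$ is non-empty, and its boundary lies in $(\mcl R_{\geq2}\cap V)\cup\{y\}$. Now apply (D4) and (D3).
\medskip

\noindent\textit{Step 3: the upper bound.}
Let $k\geq2$ and $w\in\mcl R_k$. At all times $t<D(o,w)$ close enough to $D(o,w)$, the $k$ geodesics to $w$ occupy distinct points $x_1,\dots,x_k$. Taking $t$ rational and using Step 1, we see that $\mcl R_k$ is a countable union of relatively closed sets
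\[
Y=\mcl R_k\cap H_{x_1}\cap\dots\cap H_{x_k},
\]
where the $x_i$ are distinct non-leaves at a common distance from $o$. By (D1) it suffices to show that $\dtop Y\leq0$.

Each $w\in Y$ has exactly one geodesic through each $x_i$. Let $P_w$ be the one through $x_1$. By compactness and uniqueness, $w\mapsto P_w$ is continuous on $Y$.

Fix $w\in Y$ and a point $y$ of $P_w$ strictly between $x_1$ and $w$. If $w'\in Y\cap H_y$, then $w'\neq y$ because $w'$ is a leaf, so $y$ is an interior point of $P_{w'}$. By Lemma~\ref{lem-interior}(ii), all points of $Y$ near $w'$ belong to $H_y$. Thus $Y\cap H_y$ is open and closed in $Y$. By Step 1, these sets form a neighborhood basis at $w$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-root}]
We prove the theorem with any dyadic point $o$ in place of $0$. Assertion 1 follows from Lemma~\ref{lem-count} and Proposition~\ref{prop-rank}. Since $\mcl R_{\geq2}=\mcl R_2\cup\dots\cup\mcl R_{k-1}\cup\mcl R_{\geq k}$, Proposition~\ref{prop-top} and (D2) give assertion 2.

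Suppose that $d_\gamma<d+1$. Then $\mcl R_{\geq d+2}=\emptyset$ by assertion 1. So $\mcl R_{\geq k}$ is a union of $d+2-k$ sets of dimension at most $0$, which gives equality in assertion 2. If one of $\mcl R_2,\dots,\mcl R_{d+1}$ missed $V$, then (D2) would give $\dtop(\mcl R_{\geq2}\cap V)\leq d-2$, contrary to Proposition~\ref{prop-top}. Finally, $\mcl R_1$ contains all dyadic points other than $o$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-pairs} and~\ref{thm-dense}]
By Lemma~\ref{lem-count}, $G\geq j$ implies $\rk\geq\lceil2\sqrt j\,\rceil-2$. So~\eqref{eq-pairs} follows from Proposition~\ref{prop-rank}. If $d_\gamma<d+1/2$, the rank never exceeds $2d$, and hence $G\leq(d+1)^2$.

For the remaining claims we use the concatenation argument of~\cite{AKM,Gwy}. Let $P$ be the geodesic between distinct dyadic points $z_0,w_0$, and let $u$ be its midpoint. By Lemma~\ref{lem-interior}(ii), there are neighborhoods $U\ni z_0$ and $V\ni w_0$ such that every geodesic from $U$ to $V$ traverses the middle third of $P$, in the same direction as $P$. Therefore
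\[
G(z,w)=G(z,u)\,G(u,w)=G(w_0,z)\,G(z_0,w),\qquad\forall(z,w)\in U\times V .
\]
Geodesics from $u$ to $w$ begin along $P$ and extend backwards to $z_0$. By Lemma~\ref{lem-interior}(i), two of them which separate cannot meet again before $w$. The same holds at the other end, so $(z,w)\in N(G(w_0,z),G(z_0,w))$.

The sets $U\times V$ can be taken arbitrarily small, and their union is open and dense. We conclude by applying Theorem~\ref{thm-root} with $o=z_0$ and with $o=w_0$.
\end{proof}

\section{Dimension bound for the rank}\label{sec-rank}

Here we prove Proposition~\ref{prop-rank}. In~\cite[Section 4]{Gwy}, $n$ bump functions are used to show that a tie between $n+1$ geodesics has codimension at least $n$, provided that $n$ of the geodesics each have a point not visited by the others. We replace this hypothesis by affine independence. For this we use the standard argument for singular sets of convex functions~\cite{Zaj}, which plays a similar role for minimizing measures in~\cite{Ber}.

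\begin{proof}[Proof of Proposition~\ref{prop-rank}]
Let $B$ be a closed Euclidean ball. Let $K$ be $B\times B$, $\{o\}\times B$, or a single pair of distinct dyadic points. By Lemma~\ref{lem-regular}, $\dim^\gamma K\leq s$, where $s=2d_\gamma$, $d_\gamma$ or $0$, respectively. It suffices to show that a.s.\ $\dim^\gamma(K\cap\{\rk\geq n\})\leq s-n$.
\medskip

\noindent\textit{Step 1: reducing to fixed test functions.}
Let $e_1,\dots,e_n$ be the standard basis of $\R^n$ and put $e_0=0$. Suppose that $\rk(z,w)\geq n$. Then there are geodesics $P_0,\dots,P_n$ from $z$ to $w$, a smooth compactly supported $f:\R^d\to\R^n$ from a fixed countable family, and $a\in\mathbb Q^n$, such that
\begin{equation}\label{eq-simplex}
\Big|\int f\,d\nu_{P_i}-a-e_i\Big|_1\leq\frac14,\qquad i=0,\dots,n .
\end{equation}
The $\nu_{P_i}$ have equal masses, so we may subtract from $f$ its average over the unit sphere before choosing $a$. By the Cameron--Martin theorem, the law of $h+t\cdot f$ is then equivalent to that of $h$ for each $t\in\R^n$.

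Fix $f$ and $a$. For $t\in[-1,1]^n$, write $D^t=D_{h+t\cdot f}$. Let $Z_t$ be the set of pairs in $K$ joined by $D^t$-geodesics whose $D^t$-length measures satisfy~\eqref{eq-simplex}. This is a random compact set. By Fubini's theorem and absolute continuity, it is enough to show that a.s.\ $\dim^\gamma Z_t\leq s-n$ for almost every $t$. Note that the metrics $D^t$ are uniformly bi-Lipschitz equivalent to $D_h$.
\medskip

\noindent\textit{Step 2: $t$ is a Lipschitz function of the endpoints.}
Let $(z,w)\in Z_t$ and $(z',w')\in Z_{t'}$. Let $v_i$ and $v_i'$ be the corresponding integrals in~\eqref{eq-simplex}. Measuring the geodesics of each metric in the other, Weyl scaling gives, for all $i,j$,
\begin{align*}
D^{t'}(z,w)&\leq D^t(z,w)+\xi(t'-t)\cdot v_i+C|t-t'|_\infty^2,\\
D^{t}(z',w')&\leq D^{t'}(z',w')+\xi(t-t')\cdot v'_j+C|t-t'|_\infty^2 .
\end{align*}
Choose $i,j$ with $(t-t')\cdot(e_i-e_j)\geq|t-t'|_\infty$. Adding the two inequalities and using~\eqref{eq-simplex},
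\[
\tfrac\xi2|t-t'|_\infty\leq C\big(D_h(z,z')+D_h(w,w')\big)+C|t-t'|_\infty^2 .
\]
After dividing $[-1,1]^n$ into small cubes, we can absorb the last term. So $\{(z,w,t):(z,w)\in Z_t\}$ is a finite union of graphs of Lipschitz maps from subsets of $K$ to $\R^n$.

For such a map $T$ and any $s'\geq n$, Eilenberg's inequality~\cite[2.10.25]{Fed} states that
\[
\int^*\mcl H^{s'-n}(T^{-1}(t))\,dt\leq C\,\mcl H^{s'}(K).
\]
The right side vanishes if $s'>s$. Let $s'\downarrow s$ if $s\geq n$, and take $s'=n$ otherwise.
\end{proof}

\section{Nearby geodesics intersect}\label{sec-meet}

This section is devoted to Proposition~\ref{prop-meet}. In Section~\ref{sec-noise} we reduce to a deterministic metric perturbed by independent bump functions. In Section~\ref{sec-approx} we show that part of any geodesic can be approximated, at a polynomial rate, by a geodesic $P$ between lattice points.

The main step is to show that a path which competes with $P$ up to an error $\delta$ must usually come within distance of order $\delta^{1+\ep}$ of it. In Section~\ref{sec-attract} we find many stretches of $P$ along which it is costly to stay near $P$ without coming this close. In Section~\ref{sec-detour} we show that a competitor is unlikely to stay away from all of these stretches. In Section~\ref{sec-iterate} we iterate this estimate to obtain a point of intersection.

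\subsection{Reducing to independent bump functions}\label{sec-noise}

Fix a smooth function $\psi:\R^d\to[0,1]$ which equals $1$ on $[0,1]^d$ and is supported in its double. For each dyadic cube $S$, let $\psi_S$ be the rescaled and translated copy of $\psi$ adapted to $S$. If $S$ has side $2^{-k}$ and center $x_S$, put
\[
n(S):=k+\lceil|x_S|\rceil,\qquad a_S:=b\,n(S)^{-3},
\]
where $b>0$ is a small constant. Let $X_S$ be i.i.d.\ standard Gaussians, and let $F_\infty=\sum_Sa_SX_S\psi_S$.

The Cameron--Martin norm of $h$ is a multiple of the homogeneous Sobolev norm of order $d/2$. It is scale invariant and dominated by the $H^d$ norm. So the norm of $\sum_{|S|=2^{-k}}c_S\psi_S$ is at most $C(\sum c_S^2)^{1/2}$, uniformly in $k$. For small $b$, the map $(c_S)\mapsto\xi^{-1}\sum a_Sc_S\psi_S$ is therefore a contraction from $\ell^2$ to the Cameron--Martin space. Equivalently, the covariance of $F_\infty/\xi$ is dominated by that of $h$. Hence we can write
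\[
h=h^0+F_\infty/\xi\qquad\text{modulo additive constant},
\]
where $h^0$ is independent of $(X_S)$ and has average zero over the unit sphere.

For $L\geq1$, let $\mcl E$ be the event that $|X_S|\leq n(S)+L$ for all $S$. Its probability tends to $1$ as $L\to\infty$. Define $F$ like $F_\infty$, but with each $X_S$ replaced by the nearest point of $[-n(S)-L,n(S)+L]$. Then $F$ is continuous, and $e^{|F|}\leq\Lambda$ for a deterministic $\Lambda=\Lambda(L)$. Set
\[
D_0:=D_{h^0},\qquad D:=e^F\cdot D_0 .
\]
By Weyl scaling and Lemma~\ref{lem-regular}, $D_0$ is a.s.\ regular, and on $\mcl E$ the metric $D$ is a constant multiple of $D_h$.

From now on we condition on $h^0$ and treat $D_0$ as a deterministic regular metric. It suffices to fix $L$ and $R$ and to prove Proposition~\ref{prop-meet} on $\mcl E$, for $D$-geodesics $\sigma\subset B_{R-1}(0)$. Lengths and distances refer to $D$ unless stated otherwise. They are non-decreasing in each $X_S$, and they always lie within a factor $\Lambda$ of their $D_0$-counterparts.

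Let $K$ be a closed $D_0$-neighborhood of $B_R(0)$, large enough to contain the near-geodesics and tubes considered below. Let $\mcl S(\tau)$ consist of the cubes of $\mcl S(\tau;D_0)$ which meet $K$. By (R2), for small $\tau$ these have sides between $\tau^C$ and $\tau^{c}$. So there are at most $\tau^{-C}$ of them, and each has $n(S)$ comparable to $\log(1/\tau)$. We put $c_0=1/(20\Lambda)$. Constants may depend on $D_0,L,R$, and $\delta$ always denotes a small power of $4$.

\subsection{Approximation by lattice geodesics}\label{sec-approx}

Fix points $z,w$. We call dyadic cubes $S_1,\dots,S_m$ \emph{$u$-contested with times $\theta_1,\dots,\theta_m>0$} if there are paths $\pi_0,\dots,\pi_m$ from $z$ to $w$, each of length at most $D(z,w)+u$, such that for each $j\geq1$:
\begin{itemize}
\item $\pi_j$ has $D_0$-length at least $\theta_j$ in $S_j$;
\item none of the other paths meets $2S_j$.
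\end{itemize}
The next lemma is a version of the one-point estimate of~\cite[Section 4.2]{Gwy}.

\begin{lem}\label{lem-tie}
Fix all of the variables except $x=(X_{S_1},\dots,X_{S_m})$. The set of $x$ for which $\mcl E$ occurs and the cubes are $u$-contested with times $\theta_j$ is contained in a box with sides $2\Lambda u/(a_{S_j}\theta_j)$.
\end{lem}
\begin{proof}
Let $x,x'$ belong to this set, with $x_j>x_j'$, and let $D,D'$ be the corresponding metrics. The path $\pi_0$ for $x'$ has the same length in both, so $D(z,w)\leq D'(z,w)+u$. Measuring the path $\pi_j$ for $x$ in the metric $D'$ gives
\[
D'(z,w)\leq D(z,w)+u-\Lambda^{-1}a_{S_j}(x_j-x_j')\theta_j .
\]
Now add the two inequalities.
\end{proof}

Taking $u=0$ and $m=1$, we see that the geodesic between two fixed points is a.s.\ unique on $\mcl E$.

\begin{lem}\label{lem-approx}
There is an integer $M$ such that the following holds a.s.\ on $\mcl E$, with $\Gamma_\delta:=\delta^M\Z^d\cap B_R(0)$. For each geodesic $\sigma\subset B_{R-1}(0)$ there is $c>0$ such that, for all small $\delta$, some geodesic between two points of $\Gamma_\delta$ has length at least $c$ and stays within distance $\delta/4$ of $\sigma$.
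\end{lem}
\begin{proof}
Choose $A$ with $\#\mcl S(c_0\delta)\leq\delta^{-A}$, and put $\theta=\delta^{A+2}$ and $u=\delta^{2A+4}$. By (R2), we can choose $M$ so that each point of $B_{R-1}(0)$ is within distance $u$ of $\Gamma_\delta$. Let $n=2dM+1$.

By Lemma~\ref{lem-tie}, $n$ given cubes of $\mcl S(c_0\delta)$ are $8u$-contested with times $\theta$, for given endpoints and on $\mcl E$, with probability at most $\delta^{(A+1)n}$. There are at most $C\delta^{-2dM-An}$ choices of the cubes and of endpoints in $\Gamma_\delta$. By the Borel--Cantelli lemma, a.s.\ on $\mcl E$ no such choice is contested once $\delta$ is small.

Given $\sigma$, fix $n$ disjoint non-trivial closed intervals $I_j\subset(0,|\sigma|)$. Let $P_j$ be the geodesic between points of $\Gamma_\delta$ which lie within $u$ of the ends of $\sigma|_{I_j}$. Extend $\sigma$ by paths of length at most $u$ to a path $\pi_0$ between points $z,w\in\Gamma_\delta$. Let $\pi_j$ be obtained from $\pi_0$ by replacing $\sigma|_{I_j}$ with $P_j$ and two connecting paths of length at most $u$. All of these paths have length at most $D(z,w)+8u$.

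Suppose that every $P_j$ has a point at distance more than $\delta/4$ from $\sigma$. Then $P_j$ has a segment of length $\delta/8$ at distance at least $\delta/8$ from $\sigma$. This segment has $D_0$-length at least $\theta$ in some $S_j\in\mcl S(c_0\delta)$. Since $2S_j$ has diameter at most $\delta/20$, it misses $\pi_0$ and all of the connecting paths. For small $\delta$ it also misses $P_i$ for $i\neq j$, because on each $P_i$ the function $D(\sigma(0),\cdot)$ stays within $3u$ of $I_i$. So the cubes $S_j$ are contested, which is a contradiction.
\end{proof}

\subsection{Attracting stretches}\label{sec-attract}

We use three scales $\rho\ll\ell\ll\lambda$, namely
\[
\rho:=\delta^{1-\ep},\qquad\ell:=\delta^{1/2},\qquad\lambda:=\text{the largest dyadic number at most }\delta^{\ep'} .
\]
Write $\mcl S=\mcl S(\delta^{1+\ep})$. We choose $\ep\in(0,1/10)$, and then $\ep'\in(0,\ep/20)$, so that for all small $\delta$ and all $x\in K$:
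\begin{align}
&\mcl B_{3\Lambda\rho}(x;D_0)\text{ meets at most $\delta^{-1/4}$ cubes of }\mcl S;\label{eq-count1}\\
&\mcl B_{3\Lambda g}(x;D_0)\text{ meets at most $\delta^{-\ep/10}$ cubes of }\mcl S(c_0(g\wedge\lambda)),\quad\forall g\geq\delta .\label{eq-count2}
\end{align}
Indeed, (R3) gives~\eqref{eq-count1} for small $\ep$, and it gives~\eqref{eq-count2} for $g\leq\lambda$. For $g>\lambda$ we use $\#\mcl S(c_0\lambda)\leq\lambda^{-C}$ and take $\ep'$ small.

Fix distinct $q,q'\in B_R(0)$. When the geodesic from $q$ to $q'$ is unique, call it $P$. The intervals $[i\ell,(i+1)\ell]\subset[0,|P|]$ with $i\in\Z$ are called \emph{stretches}, and the intervals $[j\lambda,(j+1)\lambda]\subset[0,|P|]$ with $j\in\Z$ are called \emph{blocks}. Each block consists of $\lambda/\ell$ stretches.

Let $U_i$ be the set of points within $D_0$-distance $\Lambda\rho$ of $P([i\ell,(i+1)\ell])$. Let $\mcl C_i$ be the class of paths which
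\begin{enumerate}[(C1)]
\item start and end within $D_0$-distance $\Lambda\rho$ of $P(i\ell)$ and $P((i+1)\ell)$, respectively;
\item have $D_0$-length at most $\Lambda\ell$, of which at least $\ell/(2\Lambda)$ lies in $U_i$;
\item avoid $2S$ for each $S\in\mcl S$ such that $2S$ meets $P$.
\end{enumerate}
Let $T_i$ be the infimum of the $D$-lengths of the paths in $\mcl C_i$. We call stretch $i$ \emph{attracting} if $T_i>\ell$. The class $\mcl C_i$ is determined by the parametrized path $P$, and its paths lie in
\[
W_i:=\mcl B_{2\Lambda\ell}(P(i\ell);D_0).
\]
Since $P$ is a geodesic, $D_0(W_i,W_{i'})\geq(|i-i'|/\Lambda-4\Lambda)\ell$.

\begin{lem}\label{lem-attract}
There is $c_1>0$ such that the following holds outside an event whose probability decays faster than every power of $\delta$, uniformly in $q,q'$. If the geodesic is unique, then each block contains at least $Z_*:=c_1\lambda\rho/\ell^2$ attracting stretches.
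\end{lem}

The proof combines concentration, a Mermin--Wagner type shift, and Harris' inequality. It follows the proof of the attractive geodesics proposition of~\cite{DEP} for lattice first passage percolation.

\begin{proof}
Condition on $(X_S)_{S\notin\mcl S}$. Let $\widetilde D$ be obtained from $D$ by resampling $(X_S)_{S\in\mcl S}$, and let $\overline D$ be its expectation. Let $\widetilde T_i$ be the infimum of the $\widetilde D$-lengths of the paths in $\mcl C_i$, where the class is still built from $P$. Put $C_1=2\Lambda^2+1$. Let $p_i$ and $p_i'$ be the probabilities, with respect to the resampled variables only, of the events $\{\widetilde T_i>\ell\}$ and $\{\widetilde T_i>\ell-C_1\rho\}$.
\medskip

\noindent\textit{Step 1: concentration.}
A geodesic between points $x,y\in K$ spends a time $t_S\leq\Lambda\delta^{1+\ep}$ in $2S$, for each $S\in\mcl S$. Each point lies in at most $C\log(1/\delta)$ of these doubles, so $\sum t_S^2\leq C\delta^{1+\ep}\log(1/\delta)$. Changing the variables by $(v_S)$ lengthens the geodesic by at most $C\sum|v_S|t_S$. Hence $D(x,y)$ is a Lipschitz function of $(X_S)_{S\in\mcl S}$, with squared Lipschitz constant at most $C\delta^{1+\ep}\log(1/\delta)$.

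Apply Gaussian concentration and a union bound over a $\delta$-net of $K$. Outside an event of probability $\exp(-\delta^{-\ep/2})$, we get
\begin{equation}\label{eq-conc}
D\leq\overline D+2\delta^{1/2}\quad\text{on }K\times K .
\end{equation}
The $\widetilde D$-distance from $P(i\ell)$ to $P((i+1)\ell)$ is at most $\min\{\widetilde T_i+2\Lambda^2\rho,\Lambda^2\ell\}$. Its expectation is therefore at most $\ell-\rho+\Lambda^2\ell p_i'$. We sum over the stretches of a block $J$ and use~\eqref{eq-conc}. Since $\lambda\rho/\ell\gg\delta^{1/2}$, this gives
\begin{equation}\label{eq-sum}
\sum_{i\in J}p_i'\geq\frac{\lambda\rho}{2\Lambda^2\ell^2}.
\end{equation}

\noindent\textit{Step 2: shifting the variables in the tube.}
By~\eqref{eq-count1}, $U_i$ meets at most $C(\ell/\rho)\delta^{-1/4}$ cubes of $\mcl S$. Let $v$ be the vector equal to $(\rho/\ell)\log^4(1/\delta)$ on these cubes and to zero elsewhere. Then $|v|_2^2\leq\delta^{1/10}$.

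Suppose that the resampled variables satisfy $|\widetilde X_S|\leq n(S)-1$ for all $S\in\mcl S$. Then adding $v$ raises $F$ by at least $c(\rho/\ell)\log(1/\delta)$ on $U_i$. By (C2), this raises $\widetilde T_i$ by more than $C_1\rho$. Moreover, the Gaussian density at $\widetilde X+v$ is at least half of that at $\widetilde X$ unless $\widetilde X\cdot v>1/2$. Both exceptional events have probability at most $\exp(-c\log^2\delta)$, so
\[
p_i\geq\tfrac12p_i'-\exp(-c\log^2\delta).
\]
Together with~\eqref{eq-sum}, this shows that on the event~\eqref{eq-conc} every block satisfies
\begin{equation}\label{eq-sum2}
\sum_{i\in J}p_i\geq\frac{\lambda\rho}{5\Lambda^2\ell^2}\geq\delta^{-\ep/2}.
\end{equation}

\noindent\textit{Step 3: returning to the original variables.}
For $\mcl P\subset\mcl S$, let $A_{\mcl P}$ be the event that the geodesic is unique and that $\mcl P=\{S\in\mcl S:2S\cap P\neq\emptyset\}$. Condition also on $(X_S)_{S\in\mcl P}$, and let $\mu$ be the product law of the remaining variables.

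The event $A_{\mcl P}$ is increasing in these variables. The geodesics of any two configurations in $A_{\mcl P}$ have lengths which do not depend on these variables, so they coincide by uniqueness. Thus $P$, the classes $\mcl C_i$ and the numbers $p_i$ are constant on $A_{\mcl P}$.

With the classes fixed in this way, the events $\{T_i>\ell\}$ are increasing. By (C3) they do not depend on $(X_S)_{S\in\mcl P}$, so they have $\mu$-probabilities $p_i$. The event with index $i$ depends only on the cubes whose doubles meet $W_i$. So these events are independent as $i$ ranges over a residue class modulo a large constant.

If~\eqref{eq-sum2} holds and $c_1$ is small, Chernoff's bound shows that, except with $\mu$-probability $\exp(-c\delta^{-\ep/2})$, at least $Z_*$ of these events occur in $J$. By Harris' inequality, the same bound holds under $\mu(\,\cdot\,|A_{\mcl P})$. Summing over the disjoint events $A_{\mcl P}$ and over the blocks completes the proof.
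\end{proof}

\subsection{Detours come close to the geodesic}\label{sec-detour}

A \emph{$\delta$-detour} of $[a,b]\subset[0,|P|]$ is a path $\pi$ from $P(a)$ to $P(b)$ of length at most $b-a+\delta$, parametrized so that it starts at time $a$. The triangle inequality gives
\begin{equation}\label{eq-level}
s-\delta\leq D(q,\pi(s))\leq s,\qquad\text{and hence}\qquad|s-s'|\leq D(\pi(s),P(s'))+\delta .
\end{equation}
We say that $\pi$ \emph{misses} a block $J\subset[a+\lambda,b-\lambda]$ if $D(\pi(s),P)>\Lambda\delta^{1+\ep}$ for all $s\in J$.

\begin{lem}\label{lem-detour}
Fix $m\geq1$. For small $\delta$, uniformly in $q,q'$, the following event has probability at most $\delta^{\ep m/2}$: $\mcl E$ occurs, and there are $m$ intervals with disjoint interiors, each of which has a $\delta$-detour that misses a block.
\end{lem}

A detour which misses a block has to stray from $P$ at every attracting stretch of that block, and this creates near-ties. The attracting stretches may be rarer than near-ties, so an unweighted first moment bound does not suffice. Instead we average over the attracting stretches, using weights which are unaffected when the tie is broken.

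\begin{proof}
There are at most $(C/\lambda)^m\leq\delta^{-\ep m/10}$ choices for the missed blocks $J_1,\dots,J_m$, which lie at mutual distances at least $2\lambda$. Fix one choice. Let $\mcl A$ be the event that the event in the lemma occurs with these blocks, that $P$ is unique, and that the conclusion of Lemma~\ref{lem-attract} holds. It suffices to show that $\mathbb P[\mcl A]\leq\delta^{4\ep m/5-o(1)}$.
\medskip

\noindent\textit{Step 1: straying produces contested cubes.}
Work on $\mcl A$, and let $\pi_j$ be the detour which misses $J_j$. Call $s\in J_j$ a \emph{stray time} if $D(\pi_j(s),P(s))>\rho$. Let $\omega_i$ be the probability measure which gives mass $1/3$ to each endpoint of stretch $i$ and spreads the remaining mass uniformly over the stretch.

The restriction of $\pi_j$ to a stretch $i$ of $J_j$ has length $\ell$ and satisfies (C3). If the stretch is attracting, then (C1) or (C2) must fail. So the stray times have $\omega_i$-measure at least $1/6$.

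For dyadic $g\in[\rho/2,C]$, put $\theta(g):=c_0\delta^{\ep/10}(g\wedge\lambda)$ and
\[
\mcl L(s,g):=\big\{S\in\mcl S(c_0(g\wedge\lambda)):S\cap\mcl B_{3\Lambda g}(P(s);D_0)\neq\emptyset,\ D_0(2S,P)\geq c_0g\big\}.
\]
This list is determined by $P$. By~\eqref{eq-count2} it has at most $\delta^{-\ep/10}$ elements.

Let $s\in J_j$ be a stray time, and choose $g$ with $g<D(\pi_j(s),P(s))\leq2g$. By~\eqref{eq-level}, $D(\pi_j(s),P)\geq(g-\delta)/2$. So the segment of $\pi_j$ of length $(g\wedge\lambda)/20$ starting at time $s$ stays within $3g$ of $P(s)$, and at distance at least $g/3$ from $P$. By the pigeonhole principle, it has $D_0$-length at least $\theta(g)$ in some $S\in\mcl L(s,g)$.

On $2S$ the function $D(q,\cdot)$ is within $\lambda/2$ of $s$. By~\eqref{eq-level}, $2S$ therefore misses the other detours. If we choose one such cube for each $j$, these cubes are $\delta$-contested for the endpoints $q,q'$, with the corresponding times $\theta(g)$. The required paths are $P$ and the $m$ paths obtained by splicing a single detour into $P$.
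\medskip

\noindent\textit{Step 2: the weights.}
Call $g$ \emph{large} if $c_0g>2\Lambda\ell$, and \emph{small} otherwise. Let $s$ lie in stretch $i$ and let $S\in\mcl L(s,g)$. If $g$ is large, then $2S$ meets none of the sets $W_{i'}$. If $g$ is small, then $2S$ meets $W_{i'}$ only when $|i-i'|\leq i_0$, for a constant $i_0$.

For a stretch $i$ of $J_j$, let $Z^{(i)}$ be the number of attracting stretches $i'$ of $J_j$ with $|i-i'|>i_0$. Define
\[
\Phi(i,g):=\begin{cases}\mathbf 1\{i\text{ is attracting}\}/(1+Z^{(i)}),&g\text{ small},\\ 1/Z_*,&g\text{ large}.\end{cases}
\]
Then
\begin{equation}\label{eq-weights}
\sum_{i\in J_j}\Phi(i,g)\leq\begin{cases}2i_0+2,&g\text{ small},\\ \ell/(c_1\rho),&g\text{ large}.\end{cases}
\end{equation}
For a tuple $\alpha=(i_j,s_j,g_j,S_j)_{j\leq m}$, where $s_j$ lies in the stretch $i_j$ of $J_j$, let
\[
\Psi_\alpha:=\prod_{j=1}^m\Phi(i_j,g_j)\,\mathbf 1\{S_j\in\mcl L(s_j,g_j)\}.
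\]
We set $\Psi_\alpha=0$ if the geodesic is not unique or is too short to contain the blocks. Let $E_\alpha$ be the event that $\mcl E$ occurs and the $S_j$ are $\delta$-contested with times $\theta(g_j)$. Write $\int d\alpha$ for summation over the $i_j,g_j,S_j$ together with integration against $\prod_j\omega_{i_j}(ds_j)$.

On $\mcl A$, if $J_j$ has $Z\geq Z_*$ attracting stretches, then $\Phi(i,g)\geq1/Z$ for each of them and for every $g$. So Step 1 gives
\begin{equation}\label{eq-lower}
\int\Psi_\alpha\mathbf 1_{E_\alpha}\,d\alpha\geq6^{-m}\quad\text{on }\mcl A .
\end{equation}

\noindent\textit{Step 3: breaking the ties.}
Fix $\alpha$, and fix all of the variables except $x=(X_{S_j})_{j\leq m}$. Suppose that $\Psi_\alpha(x)>0$. Then $P$ avoids each $2S_j$, so increasing the coordinates of $x$ changes neither $P$ nor the lists. Attracting stretches stay attracting. New ones can appear only within $i_0$ of an index $i_j$ for which $g_j$ is small, and these are not counted by any of the numbers $Z^{(i_{1})},\dots,Z^{(i_m)}$. Hence $\Psi_\alpha$ does not change.

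Let $\varphi$ be the Gaussian density on $\R^m$. On $\mcl E$ we have $|x_j|\leq C\log(1/\delta)$, so $\varphi(x)\leq C^m\varphi(x+y)$ for all $y\in[0,1/\log(1/\delta)]^m$. Averaging over such $y$ gives
\[
\Psi_\alpha(x)\varphi(x)\leq(C\log(1/\delta))^m\int_{\R^m}\Psi_\alpha\varphi\qquad\text{on }E_\alpha .
\]
We integrate this bound over the box given by Lemma~\ref{lem-tie}, and then over the other variables. Since $a_{S_j}^{-1}\leq C\log^3(1/\delta)$, we obtain
\[
\E[\Psi_\alpha\mathbf 1_{E_\alpha}]\leq\E[\Psi_\alpha]\prod_{j=1}^m\frac{\delta^{1-o(1)}}{\theta(g_j)} .
\]
Now integrate over $\alpha$, using~\eqref{eq-weights} and the bound on the sizes of the lists. Each index $j$ contributes a factor of at most
\[
\delta^{1-\ep/5-o(1)}\bigg(\sum_{g\text{ small}}\frac1g+\frac\ell\rho\sum_{g\text{ large}}\frac1{g\wedge\lambda}\bigg)\leq\frac{\delta^{1-\ep/5-o(1)}}{\rho}=\delta^{4\ep/5-o(1)} .
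\]
Comparing with~\eqref{eq-lower} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-meet}}\label{sec-iterate}

\begin{lem}\label{lem-touch}
Almost surely on $\mcl E$, the following holds for each $c>0$ and all small $\delta$. Let $P$ be the geodesic between two points of $\Gamma_\delta$, and let $I\subset[0,|P|]$ be a closed interval of length at least $c$. Then every geodesic $P'$ with $\max_{s\in I}D(P(s),P')\leq\delta/4$ intersects $P(I)$.
\end{lem}
\begin{proof}
Choose $m$ with $\ep m/2\geq2dM+1$. By the Borel--Cantelli lemma, we may assume that for all small $\delta$ the event of Lemma~\ref{lem-detour} fails for every pair in $\Gamma_\delta$. The lattices are nested, so for our path $P$ it fails at $\delta$ and at every smaller power of $4$.

Put $\delta_0=\delta$, and let $\delta_{n+1}$ be the largest power of $4$ which is at most $\delta_n^{1+\ep/2}$. Put $\mu_n=10^{-n}c/(2m)$. If $\delta$ is small, then for all $n$ we have $\Lambda\delta_n^{1+\ep}\leq\delta_{n+1}/4$ and $\delta_n^{\ep'}\leq\mu_n/100$. Call $s\in I$ an \emph{$n$-contact} if $D(P(s),P')\leq\delta_n/4$.

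We claim that for each $n$ there are $2m+1$ $n$-contacts at mutual distances at least $\mu_n$. This is clear for $n=0$. Given the claim for $n$, consider the $2m$ gaps between consecutive contacts. Each gap has a $\delta_n$-detour, made of a segment of the geodesic $P'$ and two connecting paths of length at most $\delta_n/4$.

In each gap, choose one block at scale $\delta_n$ in the second fifth and one in the fourth fifth. Fewer than $m$ blocks of each kind are missed, so at least $2m+2$ blocks are not missed. Each of these contains a time at which the detour lies on $P'$ and is within $\Lambda\delta_n^{1+\ep}$ of $P$. By~\eqref{eq-level}, there is an $(n+1)$-contact within $2\delta_n$ of this time. The new contacts are at least $\mu_n/5-4\delta_n\geq\mu_{n+1}$ apart, which proves the claim.

Thus the compact sets $P(I)$ and $P'$ lie at distance zero from each other.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-meet}]
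Let $\sigma\subset B_{R-1}(0)$ be a geodesic. Take $\delta$ small and let $P$ be given by Lemma~\ref{lem-approx}. By Lemma~\ref{lem-touch}, $\sigma$ meets both the first and the last third of $P$. Since $P$ is the only geodesic between its endpoints, $\sigma$ contains the middle third of $P$. Applying Lemma~\ref{lem-touch} to this middle third shows that any geodesic whose $\delta/4$-neighborhood contains $\sigma$ intersects $\sigma$.
\end{proof}

\appendix
\section{Appendix}

Here we prove Lemma~\ref{lem-regular}, using only the facts recalled in Section~\ref{sec-axioms}. Let $\mathfrak K$ be a smooth non-negative radial function supported in $B_{1/10}(0)$, with $\int\mathfrak K^2=1$. For a space-time white noise $W$, set
\[
\phi_{s,r}(x):=\int_s^r\int_{\R^d}\mathfrak K\Big(\frac{y-x}t\Big)t^{-(d+1)/2}\,W(dy,dt),\qquad\sw_r(x):=r^{\xi Q}e^{\xi\phi_{r,1}(x)} .
\]
We may assume that $h=\phi_{0,\infty}$ modulo additive constant, in which case $h-\phi_{0,r}$ is continuous~\cite[Remark 1.4]{DGZ}. For $s>0$, the field $\phi_{s,r}$ is smooth and has variance $\log(r/s)$. The supremum of $s|\nabla\phi_{s,r}|$ over a cube of side $s$ has uniformly Gaussian tails. Throughout, $r$ and $s$ are dyadic numbers and $B$ is a fixed Euclidean ball.

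We record two standard consequences. First, fix $\theta\in(0,1)$. A union bound shows that a.s., for all small $r$ and all $x\in B$,
\begin{equation}\label{eq-osc}
|\phi_{s,1}(y)-\phi_{r,1}(x)|\leq C\sqrt\theta\log(1/r)\quad\text{whenever }|y-x|\leq4r\text{ and }r^{1+\theta}\leq s\leq r,
\end{equation}
where $C$ depends only on $d$.

Second, the function $p\mapsto\xi Qp-\xi^2p^2/2$ takes the value $d$ at $p=d_\gamma$, and its derivative there is $\xi(Q-\gamma)>0$. So for each $p$ slightly larger than $d_\gamma$ there is $\kappa\in(0,1)$ such that
\begin{equation}\label{eq-moment}
\E\sup_{v\in S}\big(\sw_s(v)/\sw_r(v)\big)^p\leq C(s/r)^{d+\kappa},\qquad|S|=s\leq r\leq1 .
\end{equation}
In particular, with $\eta_0=\kappa/(2p)$, a.s.
\begin{equation}\label{eq-summable}
\sum_{S:\,S\cap B\neq\emptyset}\ \sup_{v\in S}\big(|S|^{-\eta_0}\sw_{|S|}(v)\big)^p<\infty .
\end{equation}

The next lemma compares distances with the weights $\sw_r$ by stringing together good shells, as in~\cite{CZ}.

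\begin{lem}\label{lem-weights}
Fix $\eta>0$. Almost surely, for all small $r$ and all $y,y'\in B$ with $|y-y'|\leq r$,
\[
D_h(y,\partial B_r(y))\geq r^\eta\sw_r(y)\qquad\text{and}\qquad D_h(y,y')\leq\sum_{s\leq r}s^{-\eta}\big(\sw_s(y)+\sw_s(y')\big).
\]
\end{lem}
\begin{proof}
\textit{Step 1: good shells.}
Consider the internal metric of $D_{\phi_{0,s}}$ on the shell $\{s/2<|\cdot-x|<2s\}$. Call $(x,s)$ \emph{good} if, in this metric, $\partial B_s(x)$ has diameter at most $As^{\xi Q}$ and lies at distance at least $s^{\xi Q}/A$ from $\partial B_{3s/2}(x)$.

The law of the continuous function $(h-h_s(x)-\phi_{0,s})(x+s\,\cdot)$ does not depend on $x$ or $s$. So by Axioms III--V, the probability that $(x,s)$ is good tends to $1$ as $A\to\infty$, uniformly in $x$ and $s$. For the diameter bound, note that by Axiom V, with high probability sufficiently close points of the sphere are joined by short paths inside the shell.

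By Axiom II, for fixed $x$ and $s=8^{-k}$, $k\geq1$, these events depend on disjoint parts of $W$. Fix a small $\theta>0$. If $A$ is large, the probability that $x$ has no good radius in $[r^{1+\theta},r/100]$ is at most $r^{3d}$. Hence a.s., for small $r$, every point $x\in(r^{1+\theta}/d)\Z^d$ near $B$ has such a radius $s(x)$. The balls $B_{s(x)}(x)$ cover a neighborhood of $B$.

A path from $y$ to $\partial B_r(y)$ starts in one of these balls and crosses its shell. Weyl scaling and~\eqref{eq-osc} now give the first inequality, provided $\theta$ is small.
\medskip

\noindent\textit{Step 2: chaining.}
Among the balls $B_{s(x)}(x)$ which meet $B_{2r}(y)$, keep those which are maximal under inclusion. Let $\mcl N_r(y)$ be the union of their boundaries. If two balls intersect and neither contains the other, then their boundaries intersect. So $\mcl N_r(y)$ is path connected. It consists of at most $Cr^{-d\theta}$ spheres. By~\eqref{eq-osc}, its $D_h$-diameter is at most $r^{-\eta}\sw_r(y)$ if $\theta$ is small.

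Every path which meets $B_{2r}(y)$ and has Euclidean diameter more than $r/50$ intersects $\mcl N_r(y)$. If $|y-y'|\leq r$, then $\mcl N_{r/2}(y')$ contains such a path. So consecutive terms of the sequence $\mcl N_r(y),\mcl N_{r/2}(y'),\mcl N_{r/4}(y'),\dots$ intersect, and the sequence shrinks to $y'$. The same is true with $y'=y$. Summing the diameters gives the second inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-regular}]
Property (R2) was recalled in Section~\ref{sec-axioms}. Since $h_r(0)$ has variance $O(\log r)$, Axiom V shows that the distance across $B_{2r}(0)\setminus B_r(0)$ tends to infinity in probability as $r\to\infty$. This gives (R1).
\medskip

\noindent\textit{Step 1: Minkowski dimension.}
Let $\tau>0$ be small. For $y\in B$, let $r(y)$ be the smallest $r$ with $r^{-\eta_0}\sw_r(y)>\tau$. By~\eqref{eq-summable}, this number exists, and only $C\tau^{-p}$ dyadic cubes $S$ contain a point $y$ with $r(y)=|S|$. If $r(y)=r(y')=r$ and $|y-y'|\leq r/2$, then Lemma~\ref{lem-weights} with $\eta=\eta_0/2$ gives $D_h(y,y')\leq C\tau$. So $B$ is covered by $C\tau^{-p}$ sets of diameter at most $C\tau$. Now let $p\downarrow d_\gamma$.
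\medskip

\noindent\textit{Step 2: cubes in which the weight fails to decay.}
We turn to (R3), for which it suffices to consider dyadic $g$. Given $\eta>0$, put $\beta=\eta/(3d)$ and $a=\kappa\beta/2$, and choose $\ep\in(0,1)$ with $3\ep p<a$. Call a dyadic cube $T$ of side $r$ \emph{spiky} if
\[
\sw_s(v)/\sw_r(v)\geq g^{3\ep}\qquad\text{for some }v\in T\text{ and some }s\leq g^\beta r.
\]
By~\eqref{eq-moment}, this has probability at most $Cg^{\kappa\beta-3\ep p}\leq g^a$. These events are independent for pairwise disjoint cubes of the same side.

Let $m$ be the largest integer with $2^{dm}\leq g^{-a/2}$. Among $2^dn$ dyadic cubes of the same side, some $n$ are pairwise disjoint. So a given cube has $2^dn$ spiky descendants $m$ generations below it with probability at most $g^{an/2}$. Put $C_2=5/\eta_0$ and choose $n$ with $an/2\geq dC_2+1$. Almost surely, for small $g$, this happens for no cube near $B$ of side at least $g^{C_2}$.
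\medskip

\noindent\textit{Step 3: proof of (R3).}
Let $x\in B$ and $\tau=g^{1+\ep}$. Suppose that $S\in\mcl S(\tau;D_h)$ meets $\mcl B_g(x;D_h)$ at a point $y$. By maximality, the double of the parent of $S$ contains a point $y'$ with $D_h(y,y')=\tau/2$.

Apply Lemma~\ref{lem-weights} with exponent $\eta'=\ep/(2C_2)\leq\eta_0/4$. Its second inequality gives $v\in\{y,y'\}$ and $s\leq C|S|$ with $s^{-2\eta'}\sw_s(v)\geq\tau$. By~\eqref{eq-summable} we have $\sw_s\leq Cs^{\eta_0}$, so $s\geq g^{C_2}$. Hence $\sw_s(v)\geq g^{1+2\ep}$. On the other hand, $D_h(x,v)\leq2g$. So the first inequality of the lemma gives $\sw_r(v)\leq g^{1-\ep}$ whenever $s\leq r\leq|v-x|$.

Let $S'$ be a dyadic cube of side $s$ containing $v$. We have shown that each ancestor of $S'$ with side in $[g^{-\beta}s,|v-x|]$ is spiky. Given $S'$, there are at most $C\log(1/g)$ possibilities for $S$, so it remains to count the cubes $S'$.

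Fix $s$. If $|v-x|\leq2g^{-\beta}s$, there are at most $Cg^{-d\beta}$ possibilities. Otherwise, fix also the largest dyadic number $r_0\leq|v-x|$. There are boundedly many possibilities for the ancestor of side $r_0$. From it we descend $m$ generations at a time, for as long as the side is at least $g^{-\beta}s$. The number of steps is bounded, and by Step 2 each step offers fewer than $2^dn$ choices. The last cube reached has side at most $2^mg^{-\beta}s\leq g^{-2\beta}s$, which leaves at most $g^{-2d\beta}$ choices for $S'$.

Summing over $s$ and $r_0$, the number of cubes $S$ is at most $Cg^{-2d\beta}\log^3(1/g)\leq g^{-\eta}$.
\end{proof}

\end{document}
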